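\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{problem}[theorem]{Problem}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\renewcommand{\P}{\mathbb P}
\newcommand{\sO}{\mathcal O}
\newcommand{\sD}{\mathcal D}
\newcommand{\sA}{\mathcal A}
\newcommand{\Spin}{\mathrm{Spin}}
\newcommand{\Kos}{\mathrm{Kos}}
\newcommand{\sHom}{\mathcal Hom}

\begin{document}
\title{Positive scalar curvature on uniruled manifolds}
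\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every uniruled complex projective manifold admits a Riemannian
metric of positive scalar curvature. Thus, on a projective manifold, positive
Chern scalar curvature can always be traded for positive Riemannian scalar
curvature, although in general not for that of a K\"ahler metric. The proof
follows a twisted square root of the canonical bundle through the minimal model
program, and uses it to give the singular models fundamental classes in real
$K$-homology. We also show that on a uniruled compact K\"ahler manifold a square
root of the canonical bundle has no cohomology. In particular, the
$\widehat A$-genus of a uniruled K\"ahler spin manifold is zero.
\end{abstract}

\maketitle
{\small\setcounter{tocdepth}{1}\tableofcontents}

\section{Introduction}

This paper concerns the scalar curvature of uniruled manifolds, that is, of
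compact complex manifolds covered by rational curves.

Yau \cite{Yau74} proved that a compact K\"ahler surface is uniruled exactly when
it has a K\"ahler metric of positive total scalar curvature. Brown \cite{Bro24}
showed that the scalar curvature can then be made positive everywhere. In higher
dimensions, a K\"ahler metric of positive total scalar curvature still forces
uniruledness. This is due to Heier--Wong \cite{HW12} in the projective case, using
\cite{BDPP13}, and it follows from Ou's theorem \cite{Ou25} in general.

For the Chern connection there is a converse. Yang \cite[Theorem~1.3]{Yang19}
proved that a compact complex manifold $X$ has a Hermitian metric of positive
Chern scalar curvature if and only if $K_X$ is not pseudo-effective (see also
\cite{CRS19}). However, the Chern and Riemannian scalar curvatures of a
non-K\"ahler metric differ by torsion terms, which this construction does not
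control. Yang conjectured that every uniruled K\"ahler manifold has a K\"ahler
metric of positive total scalar curvature \cite[Conjecture~4.7]{Yang19}. Recently,
Sha and Wang \cite{SW26} found projective counterexamples in all dimensions
$n\geq3$. They observed that their examples, which are products of a simply
connected non-spin threefold with a torus, still have Riemannian metrics of
positive scalar curvature. Our main result is that this always happens.

\begin{theorem}\label{main}
Every uniruled complex projective manifold admits a Riemannian metric of positive
scalar curvature.
\end{theorem}

There is no hypothesis on the fundamental group or on $w_2$, and the metric lives
on the given manifold. Earlier constructions apply to Fano manifolds, to smooth
Fano fibrations, and to blow-ups of manifolds which already have such a metric;
see \cite{Yau74,Bro24,MY26} and the references there.

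\begin{remark}
Positive scalar curvature does not pass from a blow-up of $X$ to $X$, even for
simply connected projective manifolds (Example~\ref{K3}). So it would not be
enough to treat one birational model. The difficulty is concentrated in the case
where the universal cover of $X$ is spin, since blowing up a point can destroy
this property and with it the index obstructions.
\end{remark}

Together with \cite{Yang19,BDPP13}, Theorem~\ref{main} gives the following
comparison of the two scalar curvatures.

\begin{corollary}\label{chern}
Let $X$ be a projective manifold. If $X$ has a Hermitian metric of positive Chern
scalar curvature, or a Gauduchon metric of positive total Chern scalar curvature,
then $X$ has a Riemannian metric of positive scalar curvature. Equivalently, if a
closed smooth manifold has no metric of positive scalar curvature, then every
projective structure on it has pseudo-effective canonical bundle.
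\end{corollary}

The nonvanishing conjecture would allow one to replace ``uniruled'' by ``of
Kodaira dimension $-\infty$'' in Theorem~\ref{main}. A proof of that conjecture is
announced in \cite{OAI26}; we do not use it.

Theorem~\ref{main} rests on two results. Let $M$ be a closed connected oriented
manifold with spin universal cover, let $\Gamma=\pi_1(M)$, and let
$u:M\to B\Gamma$ be the classifying map. Then $w_2(M)=u^*w$ for a unique
$w\in H^2(B\Gamma;\Z/2)$. A $w$-twisted spin structure on $M$ defines a class
$$\alpha(M,u)\in ko_{\dim M}(B\Gamma;w)$$
in twisted connective real $K$-homology. When $M$ is spin, this class determines
the $\widehat A$-genus, the higher $\widehat A$-genera, Hitchin's invariant and
the Rosenberg index.

\begin{theorem}\label{ko}
Let $X$ be a uniruled projective manifold whose universal cover is spin. Then
$\alpha(X,u)=0$ for every twisted spin structure on $X$.
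\end{theorem}

\begin{theorem}\label{surgery}
Let $M$ be as above, with $\dim M\geq5$. If $\alpha(M,u)=0$, then $M$ admits a
metric of positive scalar curvature.
\end{theorem}

For spin manifolds, Theorem~\ref{surgery} is due to Stolz and Jung; see
\cite{Sto94,RS01,Fuh13}. Its twisted form is the aim of the program of
Hebestreit--Joachim \cite{HJ20}. We deduce it from their splitting theorem by a
short argument.

For K\"ahler manifolds which need not be projective, we obtain the following.

\begin{theorem}\label{kahler}
Let $X$ be a uniruled compact K\"ahler manifold.
\begin{enumerate}
\item If $S$ is a holomorphic line bundle with $S^{\otimes2}\cong K_X$, then
$H^q(X,S)=0$ for all $q$. Hence, if $X$ is spin, no K\"ahler metric on $X$ has a
nonzero harmonic spinor, and $\widehat A(X)=0$.
\item If $X$ is simply connected, or if its universal cover is not spin, then $X$
admits a Riemannian metric of positive scalar curvature.
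\end{enumerate}
\end{theorem}

The relation between the $\widehat A$-genus, the Kodaira dimension and the scalar
curvature of Hermitian metrics was studied by Yang in \cite{Yang20}. The remaining
K\"ahler case of Theorem~\ref{main} is not settled here; see Section~\ref{open}.

We outline the proof of Theorem~\ref{ko}. The minimal model program leads from
$X$ to a Mori fibre space through singular varieties. It extracts no divisors, so
a square root of $K_X$ survives on every model as a self-dual Cohen--Macaulay
sheaf. This sheaf has no higher direct images on either side of a flip, and its
derived direct image to the base of the Mori fibre space is zero. We attach to
each such sheaf a class in real $K$-homology, compatibly with direct images. The
class in $ko_{2n}(B\Gamma;w)$ is then unchanged by each step, and it is zero at
the end.

The construction of these classes is a real, twisted version of the
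Riemann--Roch theorem of Baum--Fulton--MacPherson \cite{BFM79}. It uses Balmer's
Witt groups \cite{Bal00}, the idea of Walter's projective bundle theorem
\cite{Wal03}, and the passage from symmetric complexes to real $K$-theory, for
which see \cite{Zib11}. The use of birational invariance to extend genera to
singular varieties appears in Totaro's work \cite{Tot00}.

\section{Preliminaries}

\subsection{Twisted spin structures}
A \emph{twist} on a space $T$ is a map $w:T\to K(\Z/2,2)$. We represent it by a
\v Cech cocycle $(w_{ijk})$ with values $\pm1$, and denote its pull-backs by the
same letter. A homotopy of twists induces an isomorphism of the corresponding
gerbes. A twist on a compact subpolyhedron of a manifold extends to a
neighbourhood, and the germ of the extension is unique up to isomorphism.

A \emph{twisted} sheaf or vector bundle consists of local objects with gluing
isomorphisms satisfying $g_{ij}g_{jk}g_{ki}=w_{ijk}$. Its dual is again twisted,
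and the tensor product of two twisted objects is untwisted. Direct images are
defined whenever the twist is pulled back from the target. On a compact
polyhedron there are twisted real bundles of positive rank, and twisted bundles
define the groups $KO^0(T,T';w)$ and $KU^0(T,T';w)$ \cite{DK70}.

A \emph{twisted spin structure} on an oriented vector bundle is a lift of its
transition functions to the spin group which satisfies the same twisted cocycle
condition. It has a twisted Atiyah--Bott--Shapiro Thom class \cite{ABS64}. On a
complex manifold $X$, twisted spin structures correspond to twisted holomorphic
line bundles $S$ with an isomorphism $S^{\otimes2}\cong K_X$.

Let $\Omega_m(T;w)$ be the bordism group of twisted spin $m$-manifolds over $T$.
Fundamental classes give natural transformations of twisted homology theories
$$\Omega_m(T;w)\xrightarrow{\ \alpha\ }ko_m(T;w)\longrightarrow KO_m(T;w),$$
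which are compatible with Thom isomorphisms \cite{HJ20}. The cofibre of
$ko\to KO$ has homotopy only in degrees $\leq-4$. By the Atiyah--Hirzebruch
spectral sequence,
\begin{equation}\label{conn}
ko_m(T;w)\cong KO_m(T;w)\qquad\text{if $T$ is a CW complex with }\dim T\leq m.
\end{equation}

\subsection{Positive scalar curvature and bordism}
Let $\Omega_m^+(T;w)\subset\Omega_m(T;w)$ be the subgroup of classes represented
by manifolds of positive scalar curvature. The following results are based on the
surgery theorem of Gromov--Lawson and Schoen--Yau \cite{GL80,SY79}.

\begin{theorem}\label{bordism}
Let $M$ be a closed connected oriented manifold of dimension $m\geq5$, with
classifying map $u:M\to B\Gamma$. Then $M$ has a metric of positive scalar
curvature in each of the following cases.
\begin{enumerate}
\item The universal cover is not spin and $u_*[M]=0$ in $H_m(B\Gamma;\Z)$
\cite{RS01,Fuh13}.
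\item The universal cover is spin and $[M,u]\in\Omega_m^+(B\Gamma;w)$
\cite{RS01,HJ20,EF21}.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{homotopy}\leavevmode
\begin{enumerate}
\item \emph{(Stolz \cite{Sto94})} Let $T$ be a CW complex. Every element in the
kernel of $\alpha:\Omega_m^{\Spin}(T)\to ko_m(T)$ has an odd multiple represented
by an $\mathbb{HP}^2$-bundle with structure group $PSp(3)$ over a spin manifold,
with the map to $T$ factoring through the base.
\item \emph{(Stolz, Jung, F\"uhring \cite{Sto94,RS01,Fuh13})} For a finitely
presented group $\Gamma$ and $m\geq5$, every element in the kernel of
$\alpha:\Omega_m^{\Spin}(B\Gamma)\to ko_m(B\Gamma)$ is represented by a manifold
of positive scalar curvature.
\item \emph{(Hebestreit--Joachim \cite{HJ20})} After localization at $2$, twisted
spin bordism has an Anderson--Brown--Peterson splitting in which $\alpha$ is the
projection to one factor. In particular, for every CW pair $(T,T')$ with a twist,
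the map $\alpha:\Omega_m(T,T';w)_{(2)}\to ko_m(T,T';w)_{(2)}$ is surjective.
\end{enumerate}
\end{theorem}

\subsection{Birational geometry}
We use the terminology of \cite{KM98}. A \emph{contraction} is a projective
surjective morphism of normal varieties with connected fibres. Sheaves are
analytic sheaves. We need the following facts.
\begin{enumerate}
\item[(B1)] If $X$ is a uniruled projective manifold, there is a finite sequence
$X=X_0\dashrightarrow\cdots\dashrightarrow X_k$ of $K$-negative divisorial
contractions and flips, ending with a Mori fibre space $X_k\to B$. The $X_i$ are
projective, $\Q$-factorial and terminal \cite[Corollary~1.3.3]{BCHM10}.
\item[(B2)] Let $f:Y\to Z$ be a contraction, $(Y,\Theta)$ a klt pair, and $D$ a
$\Q$-Cartier Weil divisor. If $D-(K_Y+\Theta)$ is $f$-nef and $f$-big, then
$R^qf_*\sO_Y(D)=0$ for $q>0$. This also holds for complex analytic varieties
\cite[Section~5]{Fuj22}.
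\item[(B3)] If $D$ is a $\Q$-Cartier Weil divisor on a klt variety, then $\sO(D)$
is Cohen--Macaulay \cite[Corollary~5.25]{KM98}. The proof is local and applies to
analytic germs.
\item[(B4)] If $f:Y\to Z$ is a contraction, $(Y,\Delta)$ is klt, and
$-(K_Y+\Delta)$ is $f$-nef and $f$-big, then $f_*:\pi_1(Y)\to\pi_1(Z)$ is an
isomorphism \cite{Tak03}.
\end{enumerate}

\subsection{Symmetric objects}
Let $\sD$ be a $\C$-linear triangulated category with a duality $\sharp$. A
\emph{symmetric object} is an object $F$ with a symmetric isomorphism
$F\to F^\sharp$. It is \emph{metabolic with Lagrangian $L$} if it is isometric to
the cone of a symmetric morphism $L^\sharp[-1]\to L$ with its induced form. The
Witt group $W(\sD)$ consists of symmetric objects modulo metabolic ones. If $\sA$
is a thick subcategory stable under $\sharp$, then
\begin{equation}\label{loc}
W(\sA)\longrightarrow W(\sD)\longrightarrow W(\sD/\sA)
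\end{equation}
is exact \cite{Bal00,Bal05}. Multiplying a form by a nonzero complex number does
not change its isometry class.

\section{Manifolds with spin universal cover}

\noindent\emph{The proof of Theorem \ref{surgery}.}
Put $m=\dim M$ and $x=[M,u]\in\Omega_m(B\Gamma;w)$. We show that the subgroup
$\Omega^+_m(B\Gamma;w)$ contains both $2^kx$, for some $k$, and an odd multiple of
$x$. It then contains $x$, and Theorem~\ref{bordism}(2) applies.

\medskip
\noindent\emph{Step 1. Powers of $2$.}
Let $\Gamma'$ be the central extension of $\Gamma$ by $\Z/2$ classified by $w$.
The twist is trivialized on $B\Gamma'$. The map $B\Gamma'\to B\Gamma$ has fibre
$B\Z/2$, so it is an isomorphism on homology with coefficients in $\Z[1/2]$. By
the Atiyah--Hirzebruch spectral sequence, the maps
$$\Omega_m^{\Spin}(B\Gamma')\to\Omega_m(B\Gamma;w),\qquad
ko_m(B\Gamma')\to ko_m(B\Gamma;w)$$
become isomorphisms after inverting $2$. Hence, for large $k$, the class $2^kx$ is
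the image of a class in the kernel of $\alpha$ on $\Omega^{\Spin}_m(B\Gamma')$.
Theorem~\ref{homotopy}(2) gives $2^kx\in\Omega_m^+(B\Gamma;w)$.

\medskip
\noindent\emph{Step 2. Odd multiples.}
We localize all groups at $2$ and use the mapping cylinder to regard $u$ as an
inclusion. Let $x'=[M,\mathrm{id}]\in\Omega_m(M;w)$. Since $u_*\alpha(x')=0$, we
have $\alpha(x')=\partial y$ for some $y\in ko_{m+1}(B\Gamma,M;w)$. By
Theorem~\ref{homotopy}(3), $y=\alpha(z)$ for some $z\in\Omega_{m+1}(B\Gamma,M;w)$.
The class $x''=x'-\partial z\in\Omega_m(M;w)$ satisfies
$$u_*x''=x,\qquad \alpha(x'')=0 .$$

On $M$ the twist comes from a vector bundle, namely $TM$. Let $\mathrm{Th}$ be its
Thom space. The Thom isomorphisms
$$\widetilde\Omega^{\Spin}_{2m}(\mathrm{Th})\cong\Omega_m(M;w),\qquad
\widetilde{ko}_{2m}(\mathrm{Th})\cong ko_m(M;w)$$
commute with $\alpha$. The first is given by taking the transverse preimage of the
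zero section. Apply Theorem~\ref{homotopy}(1) to $\mathrm{Th}$, and make the map
on the base of the resulting bundle transverse to the zero section. We find that
an odd multiple of $x''$ is represented by an $\mathbb{HP}^2$-bundle with
structure group $PSp(3)$. This group acts by isometries, so shrinking the fibres
gives positive scalar curvature. Applying $u_*$ completes the proof. \qed

\section{Fundamental classes of singular varieties}

\subsection{Real Euler classes}
Let $(T,T')$ be a compact polyhedral pair with a twist $w$. We consider bounded
complexes $(E,d)$ of twisted complex vector bundles on $T$ which are exact over
$T'$. The odd operator $d+d^*$ defines the Euler class
$e_\C(E)\in KU^0(T,T';w)$. A \emph{symmetric complex} is such a complex with a
symmetric chain map $b:E\otimes E\to\C$ whose adjoint $\varphi:E\to E^\vee$ is a
homotopy equivalence. We call it \emph{strict} if $\varphi$ is an isomorphism. We
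write $r:KU\to KO$ for realification.

For a complex vector bundle $V$, let $\Kos(V)$ be the Koszul complex of the zero
section on the total space of $V$. It has $\Lambda^jV^\vee$ in degree $-j$. The
wedge product gives it a symmetric form with values in
$\det V^\vee[\operatorname{rk}V]$.

\begin{lemma}\label{euler}
Every symmetric complex has a class $e(E,b)\in KO^0(T,T';w)$ with the following
properties.
\begin{enumerate}
\item It is additive, commutes with pull-backs, and depends only on the isometry
class of $(E,b)$ in the homotopy category.
\item If $(E,b)$ is metabolic with Lagrangian $L$, then $e(E,b)=r(e_\C(L))$.
\item It is multiplicative for tensor products with untwisted symmetric complexes.
\item Let $V$ have rank $4k$, and let $S$ be a twisted line bundle with
$S^{\otimes2}\cong\det V$. Then $e(S\otimes\Kos(V)[-2k])$ is the Thom class of the
corresponding twisted spin structure on $V$.
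\end{enumerate}
\end{lemma}

\begin{proof}
Suppose first that $E$ is strict. Choose a Hermitian metric $h$ for which the
$E^q$ are mutually orthogonal and the antilinear map $J$ defined by
$b(x,y)=h(x,Jy)$ is an isometry. By polar decomposition such metrics exist, and
any two are joined by a path of such metrics. Since $b$ is a symmetric chain map,
on $E^q$ we have
$$J^2=(-1)^q,\qquad d^*J=(-1)^qJd .$$
Put $\sigma=(-1)^{q(q-1)/2}J$ on $E^q$. Then $\sigma$ is an antilinear involution
which preserves parity and commutes with $d+d^*$. Its fixed bundle is a
$\Z/2$-graded twisted real bundle, with an odd operator which is invertible over
$T'$. This defines $e(E,b)$.

In general, the cone of $\varphi$ is exact, so its middle differential
$$\delta:E^0\oplus(E^1)^\vee\longrightarrow E^1\oplus(E^0)^\vee$$
has locally constant rank. This map is a symmetric form on its source. It
therefore induces a nondegenerate symmetric form on
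$Q=(E^0\oplus(E^1)^\vee)/\ker\delta$. We obtain a strict symmetric complex
$$E'=\big(\cdots\to(E^2)^\vee\to(E^1)^\vee\to Q\to E^1\to E^2\to\cdots\big).$$
There is a chain map $E\to E'$ given by $\varphi$ in negative degrees, by
$x\mapsto[(x,0)]$ in degree zero, and by the identity in positive degrees. It
preserves the forms. Its cone is an extension of the cone of the identity of
$E^{\geq1}$ by a truncation of the cone of $\varphi$, so it is a homotopy
equivalence. If $E$ is strict, then $E'\cong E$. We set $e(E,b)=e(E')$.

(1) The construction is additive and commutes with pull-backs. It is therefore
invariant under continuous deformations. It gives zero on a contractible complex
with the zero form. Two homotopy equivalent complexes become isomorphic after
adding contractible ones. Two chain homotopic forms are joined by a line segment
of forms whose adjoints are homotopy equivalences. This proves (1).

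(2) By (1) we may assume that $E$ is the cone of a symmetric chain map
$v:L^\vee[-1]\to L$, with the standard pairing on $L\oplus L^\vee$. Replace $v$ by
$tv$, where $0\leq t\leq1$. At $t=0$ the involution $\sigma$ exchanges the two
summands, and its fixed bundle is the real bundle underlying $L$.

(3) We may assume both complexes are strict. The involution on their tensor
product is then the tensor product of the involutions, and the operator is the
usual graded product.

(4) The graded bundle $S\otimes\Lambda^\bullet V^\vee$ is the complex twisted
spinor bundle of $V$, and $d+d^*$ is Clifford multiplication \cite{ABS64}. It is
associated with a representation of
$\{(A,s)\in U(4k)\times U(1):s^2=\det A\}\subset\Spin(8k)$. On this representation
$\sigma$ is a real structure commuting with Clifford multiplication. By Schur's
lemma such a structure is unique up to a constant phase. Its fixed space is
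therefore the real spinor module.
\end{proof}

\subsection{Homology classes of symmetric objects}
Fix an integer $n$. Let $M$ be a complex manifold with a twist $w$, and let
$Z\subset M$ be a compact analytic subset. Denote by $\sD_Z(M)$ the derived
category of twisted $\sO_M$-modules with bounded coherent cohomology supported in
$Z$. Its objects are perfect complexes. We give it the duality
$$F^\sharp=R\sHom\big(F,K_M[\dim M-n]\big).$$
By Grothendieck--Serre duality, symmetric objects and Lagrangians are preserved by
direct images under closed embeddings of manifolds and under projections
$\P^a\times M\to M$. We shall define
$$\kappa_M(F)\in KO_{2n}(Z;w)$$
for every symmetric object $F$. It will depend only on the germ of $M$ along $Z$,
and will be compatible with enlarging $Z$.

Let $T$ be a compact regular neighbourhood of $Z$. Tensoring with the sheaf of
continuous functions turns an object $F$ into a perfect complex over a soft sheaf
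of rings. Over $T$, such a complex is represented by a bounded complex of twisted
vector bundles, and morphisms are homotopy classes of chain maps. This is
\cite[\S2]{Ill71}, applied to the endomorphism algebra of one twisted bundle of
positive rank. The representing complex is exact over $\partial T$. The complex
orientation of $T$ and Bott periodicity give a class
$$\kappa^\C_M(F)=e_\C(F)\cap[T,\partial T]\in KU_{2n}(Z;w).$$
It is additive on exact triangles. It is unchanged by direct image under the zero
section of a vector bundle, because the Koszul complex is the complex Thom class.

Call a complex manifold $W$ \emph{admissible} if it is equipped with a holomorphic
volume form and $\dim W-n=4l$ for some integer $l$. The volume form gives $W$ a
spin structure. If $F\in\sD_Z(W)$ is symmetric, then $F[-2l]$ has a symmetric form
with values in $\sO_W$. Averaging a chain representative of this form with its
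transpose gives a symmetric complex on $T$. Using Poincar\'e--Lefschetz duality
and real Bott periodicity, we define
$$\kappa_W(F)=e(F[-2l])\cap[T,\partial T]\in KO_{2n+8l}(Z;w)\cong KO_{2n}(Z;w).$$

Every complex manifold $M$ is a closed submanifold of an admissible one, for
instance of the total space of $K_M\oplus\sO_M^{\oplus s}$ for suitable $s$.

\begin{lemma}\label{embed}
Let $F\in\sD_Z(M)$ be symmetric, and let $i:M\to W$ be a closed embedding into an
admissible manifold. Then $\kappa_M(F):=\kappa_W(i_*F)$ does not depend on $i$ or
$W$. Consequently, $\kappa$ commutes with direct images under closed embeddings of
manifolds. If $F$ is metabolic with Lagrangian $L$, then
\begin{equation}\label{met}
\kappa_M(F)=r\big(\kappa^\C_M(L)\big).
\end{equation}
\end{lemma}

\begin{proof}
Let $V$ be the normal bundle of $M$ in $W$, of rank $c$, and let $\Omega$ be the
volume form of $W$. Consider the deformation to the normal cone
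$t:\mathcal W\to\C$. It is a submersion, with fibre $V$ over $0$ and fibre $W$
elsewhere, and it contains $M\times\C$. The form $t^{-c}\Omega$ extends to a
nowhere vanishing relative volume form. The direct image of $F\boxtimes\sO_\C$
carries a symmetric form, and restricts on each fibre to the direct image of $F$.
Near $Z\times[0,1]$ the family is differentiably a product. By homotopy
invariance, we may therefore assume that $W$ is the total space of $V$, with the
volume form given by an isomorphism $\det V\cong K_M$.

Suppose that $U$ is a bundle on $M$ with trivialized determinant and with rank
divisible by $4$. Replacing $V$ by $V\oplus U$ tensors the complex with $\Kos(U)$.
By Lemma~\ref{euler}(3) and (4), this multiplies $e$ by the Thom class of $U$. So
it does not change the dual homology class.

Now let $V$ and $V'$ be two choices. Their ranks agree modulo $4$. Choose $s$ with
$\operatorname{rk}V+1+s\equiv0\pmod4$. Then
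$$V\oplus\big(V'\oplus K_M^{-1}\oplus\sO^{\oplus s}\big)\cong
V'\oplus\big(V\oplus K_M^{-1}\oplus\sO^{\oplus s}\big).$$
Both bundles in parentheses are of the type just considered. The two resulting
volume forms agree up to a constant, which does not affect the class. This proves
the independence.

Given a closed embedding $M\subset M'$, use one admissible manifold containing
$M'$ to compute both classes. Finally, \eqref{met} follows from
Lemma~\ref{euler}(2), because $r$ is $KO$-linear and the complex orientation of an
admissible manifold is the complexification of its spin orientation.
\end{proof}

\begin{lemma}\label{proj}
Let $q:\P^a\times M\to M$ be the projection, with $a$ even and with the twist
pulled back from $M$. For every symmetric $F\in\sD_{\P^a\times Z}(\P^a\times M)$,
$$q_*\kappa_{\P^a\times M}(F)=\kappa_M(Rq_*F)\qquad\text{in }KO_{2n}(Z;w).$$
\end{lemma}

\begin{proof}
Write $a=2b$ and $\sD=\sD_{\P^a\times Z}(\P^a\times M)$. Let $\sD_j\subset\sD$
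consist of the objects $q^*G\otimes\sO(-j)$ with $G\in\sD_Z(M)$. Beilinson's
resolution of the diagonal of $\P^a$ gives a semiorthogonal decomposition
$$\sD=\langle\sD_a,\dots,\sD_1,\sD_0\rangle .$$

\medskip
\noindent\emph{Claim 1. For every $L\in\sD$, one has
$q_*\kappa^\C(L)=\kappa^\C(Rq_*L)$.}

Both sides are additive on exact triangles. For $L=q^*G\otimes\sO(-j)$, both are
equal to $\chi(\P^a,\sO(-j))\,\kappa^\C(G)$, by Riemann--Roch on $\P^a$.

\medskip
\noindent\emph{Claim 2. The map $Rq_*:W(\sD)\to W(\sD_Z(M))$ is injective.}

The kernel of the functor $Rq_*$ is $\sA=\langle\sD_a,\dots,\sD_1\rangle$. Since
$q^*$ is a fully faithful left adjoint, $Rq_*$ identifies $\sD/\sA$ with
$\sD_Z(M)$, compatibly with the dualities. By \eqref{loc}, it suffices to show that
$W(\sA)=0$.

Since $K_{\P^a}=\sO(-a-1)$, the duality exchanges $\sD_j$ and $\sD_{a+1-j}$. Hence
it exchanges
$$\sA'=\langle\sD_b,\dots,\sD_1\rangle\quad\text{and}\quad
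\sA''=\langle\sD_a,\dots,\sD_{b+1}\rangle ,$$
and $\operatorname{Hom}(\sA',\sA'')=0$. Every $A\in\sA$ lies in an exact triangle
$A'\to A\to A''\to A'[1]$ with $A'\in\sA'$ and $A''\in\sA''$. This triangle is
functorial and unique up to a unique isomorphism. A symmetric form on $A$ thus
identifies the triangle with its dual. So $A$ is metabolic with Lagrangian $A'$,
which proves Claim~2.

\medskip
Put $\epsilon(F)=q_*\kappa(F)-\kappa(Rq_*F)$. This is additive. By \eqref{met} and
Claim~1 it vanishes on metabolic objects, so it factors through $W(\sD)$. Let
$s:M\to\P^a\times M$ be a constant section. Since $Rq_*s_*$ is the identity,
Claim~2 shows that $F$ and $s_*Rq_*F$ have the same Witt class. By
Lemma~\ref{embed}, $\epsilon$ vanishes on the image of $s_*$. Hence
$\epsilon(F)=0$.
\end{proof}

\subsection{Theta sheaves}

\begin{definition}
Let $Y$ be a normal projective variety of dimension $n$ with a twist $w$. A
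\emph{theta sheaf} on $Y$ is a coherent twisted sheaf $S$ of rank one which is
maximal Cohen--Macaulay and satisfies $S\cong\sHom(S,\omega_Y)$.
\end{definition}

A theta sheaf is reflexive, so its only endomorphisms are scalars. Let $i:Y\to M$
be a closed embedding into a manifold, with the twist extended to $M$. Since $S$
is maximal Cohen--Macaulay, $(i_*S)^\sharp=i_*\sHom(S,\omega_Y)\cong i_*S$. Thus
$i_*S$ has a nondegenerate form, unique up to a scalar. Over the smooth locus of
$Y$ this form is the direct image of a pairing on a line bundle, so it is
symmetric. Therefore $i_*S$ is a symmetric object, in a unique way up to isometry.

Choose an embedding of $Y$ into a projective space of even dimension, and let $M$
be a small neighbourhood of $Y$. Using \eqref{conn}, we define
$$[Y,S]=\kappa_M(i_*S)\in KO_{2n}(Y;w)=ko_{2n}(Y;w).$$

\begin{proposition}\label{RR}
The class $[Y,S]$ does not depend on the embedding, and has the following
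properties.
\begin{enumerate}
\item If $Y$ is smooth, it is the fundamental class of the twisted spin structure
defined by $S$.
\end{enumerate}
Let $f:Y\to Z$ be a contraction, and suppose that the twist is pulled back from
$Z$.
\begin{enumerate}\setcounter{enumi}{1}
\item If $f$ is birational and $R^qf_*S=0$ for $q>0$, then $f_*S$ is a theta sheaf
and $f_*[Y,S]=[Z,f_*S]$.
\item If $Rf_*S=0$, then $f_*[Y,S]=0$ in $ko_{2n}(Z;w)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $f:Y\to Z$ be any contraction, possibly the identity. Choose embeddings
$Y\subset\P^a$ and $Z\subset\P^{a'}$, with $a$ and $a'$ even, and small
neighbourhoods $M$ and $M'$ of $Y$ and $Z$. The graph of $f$ embeds $Y$ in
$\P^a\times\P^{a'}$. Near the graph, the twists pulled back from $M$ and from $M'$
are isomorphic. Let $\gamma\in KO_{2n}(Y;w)$ be the class of $S$ computed in this
embedding. Lemma~\ref{proj} for $M\times\P^{a'}\to M$ gives
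$\gamma=\kappa_M(i_*S)$. The same lemma for $\P^a\times M'\to M'$ then gives
\begin{equation}\label{push}
f_*\kappa_M(i_*S)=\kappa_{M'}(i'_*Rf_*S),
\end{equation}
where $i':Z\to M'$ is the inclusion. Taking $f$ to be the identity proves the
independence of the embedding.

Statement (3) follows from \eqref{push} and \eqref{conn}. In (2), the sheaf
$i'_*f_*S$ is a symmetric object, so its dual is concentrated in degree zero. This
means that $f_*S$ is maximal Cohen--Macaulay and isomorphic to
$\sHom(f_*S,\omega_Z)$. It has rank one, so it is a theta sheaf. Its form is unique
up to isometry, and (2) follows from \eqref{push}.

For (1), Lemma~\ref{embed} allows us to compute the class in the total space $W$
of $V=K_Y\oplus\sO_Y^{\oplus3}$. The direct image of $S$ is $S\otimes\Kos(V)$. By
Lemma~\ref{euler}(4), its real Euler class is the twisted Thom class of the normal
bundle of $Y$ in the spin manifold $W$. The dual of this class is the twisted
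fundamental class of $Y$.
\end{proof}

\section{Square roots of the canonical bundle and the minimal model program}

The next lemma is stated for pairs and for analytic varieties, since we use it
again in Section~\ref{seckahler}. For Theorem~\ref{main} only the case $E=0$ is
needed.

\begin{lemma}\label{vanish}
Let $(Y,E)$ be a dlt pair, where $E$ is reduced and $\Q$-Cartier. Let $f:Y\to Z$
be a contraction in a $(K_Y+E)$-minimal model program, so that $-(K_Y+E)$ is
$f$-ample. Let $S$ be a reflexive sheaf of rank one on $Y$, possibly twisted by a
twist from $Z$, whose reflexive square is $\omega_Y(E)$. Then $R^qf_*S=0$ for
$q>0$. Moreover:
\begin{enumerate}
\item if $\dim Z<\dim Y$, then $f_*S=0$;
\item if $f$ is divisorial, then $f_*S$ is reflexive;
\item if $f$ is small, with flip $f^+:Y^+\to Z$, and $S^+$ is the reflexive
transform of $S$, then $Rf^+_*S^+=f_*S$.
\end{enumerate}
\end{lemma}

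\begin{proof}
The statements are local on $Z$. After shrinking $Z$, we may assume that the twist
is trivial and $S=\sO_Y(D)$, where $2D\sim K_Y+E$. For small rational
$\varepsilon>0$, the pair $(Y,(1-\varepsilon)E)$ is klt and
$$D-\big(K_Y+(1-\varepsilon)E\big)\sim_\Q-\tfrac12(K_Y+E)+\varepsilon E$$
is $f$-ample. So $R^qf_*S=0$ for $q>0$, by (B2).

(1) The sheaf $f_*S$ is torsion free. It vanishes at a general point, because $-D$
is ample on a general fibre.

(2) Put $D_Z=f_*D$. Since $f$ is $(K_Y+E)$-negative, $D-f^*D_Z$ is effective and
exceptional. Hence $f_*\sO_Y(D)=\sO_Z(D_Z)$.

(3) Both $f$ and $f^+$ are small, so $f_*S=f_*^+S^+$. Choose a general effective
divisor $A\sim_\Q-(K_Y+(1-\varepsilon)E)$, and put $\Delta=(1-\varepsilon)E+A$.
Then $(Y,\Delta)$ is klt and $K_Y+\Delta\sim_\Q0$. Its transform $(Y^+,\Delta^+)$
is crepant to it, and is therefore klt. The pair $(Y^+,E^+)$ is dlt. By convexity,
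$(Y^+,\Theta)$ is klt for $\Theta=\frac12(E^++\Delta^+)$. Now
$$D^+-(K_{Y^+}+\Theta)\sim_\Q-\tfrac12(K_{Y^+}+\Delta^+)\sim_\Q0 .$$
This divisor is $f^+$-nef, and it is $f^+$-big because $f^+$ is birational. By
(B2), $R^qf^+_*S^+=0$ for $q>0$.
\end{proof}

Let $X$ be a uniruled projective manifold of dimension $n$, and put
$\Gamma=\pi_1(X)$. We write the sequence in (B1) as
\begin{equation}\label{mmp}
X=X_0\xrightarrow{f_0}Z_0\xleftarrow{f_0^+}X_1\xrightarrow{f_1}\cdots
\xleftarrow{f_{k-1}^+}X_k\xrightarrow{f_k}Z_k=B,
\end{equation}
where $\dim B<n$, and $f_i^+$ is the identity if $f_i$ is divisorial.

\begin{lemma}\label{pi}
Every map in \eqref{mmp} induces an isomorphism of fundamental groups.
\end{lemma}

\begin{proof}
For $f_i$, apply (B4) with $\Delta=0$. For a flip, choose an ample divisor $H$ on
$Z_i$ such that $f_i^*H-K_{X_i}$ is ample, and take a general effective
$\Delta\sim_\Q f_i^*H-K_{X_i}$. Then $(X_{i+1},\Delta^+)$ is klt, and
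$K_{X_{i+1}}+\Delta^+$ is $\Q$-linearly trivial over $Z_i$. So (B4) applies to
$f_i^+$.
\end{proof}

Since $B\Gamma$ is aspherical, Lemma~\ref{pi} gives maps $u_i:X_i\to B\Gamma$ and
$v_i:Z_i\to B\Gamma$ such that
\begin{equation}\label{maps}
u_0=u,\qquad u_i\simeq v_i\circ f_i,\qquad u_{i+1}=v_i\circ f_i^+ .
\end{equation}

\medskip
\noindent\emph{The proof of Theorem \ref{ko}.}
Pull the twist $w$ back to $X_i$ and $Z_i$ by these maps. Fix homotopies in
\eqref{maps}. They identify the twist on $X_i$ with the pull-back of the twist on
$Z_i$. Let $S_0$ be the twisted square root of $K_X$ corresponding to the given
twisted spin structure. By Proposition~\ref{RR}(1),
$$\alpha(X,u)=u_{0*}[X_0,S_0].$$

Suppose that a theta sheaf $S_i$ on $X_i$ has been constructed, where $i<k$. Its
reflexive square is $\omega_{X_i}$. By Lemma~\ref{vanish} and
Proposition~\ref{RR}(2), the sheaf $f_{i*}S_i$ is a theta sheaf on $Z_i$, and
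$$f_{i*}[X_i,S_i]=[Z_i,f_{i*}S_i].$$
If $f_i$ is divisorial, put $S_{i+1}=f_{i*}S_i$. If $f_i$ is small, let $S_{i+1}$
be the reflexive transform of $S_i$. Its reflexive square is $\omega_{X_{i+1}}$, so
locally it is the sheaf of a $\Q$-Cartier divisor. By (B3) it is a theta sheaf.
Lemma~\ref{vanish}(3) and Proposition~\ref{RR}(2) give
$$f^+_{i*}[X_{i+1},S_{i+1}]=[Z_i,f_{i*}S_i].$$
In both cases, applying $v_{i*}$ yields
$$u_{i*}[X_i,S_i]=u_{i+1*}[X_{i+1},S_{i+1}]\qquad\text{in }ko_{2n}(B\Gamma;w).$$

At the last step $Rf_{k*}S_k=0$, by Lemma~\ref{vanish}(1). Therefore
Proposition~\ref{RR}(3) gives
$$\alpha(X,u)=u_{k*}[X_k,S_k]=v_{k*}f_{k*}[X_k,S_k]=0. \qed$$

\medskip
\noindent\emph{The proof of Theorem \ref{main}.}
If $n=1$, then $X=\P^1$. If $n=2$, then $X$ is an iterated blow-up of $\P^2$ or of
a $\P^1$-bundle over a curve. The result then follows from \cite{Bro24}, or from
the connected sum theorem of \cite{GL80}.

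Let $n\geq3$. If the universal cover of $X$ is spin, we apply Theorem~\ref{ko} and
Theorem~\ref{surgery}. Suppose that it is not spin. A birational morphism sends
the integral fundamental class to the integral fundamental class. So
\eqref{maps} gives
$$u_*[X]=u_{k*}[X_k]=v_{k*}f_{k*}[X_k]\qquad\text{in }H_{2n}(B\Gamma;\Z).$$
This class is zero, because $\dim B<n$. Theorem~\ref{bordism}(1) completes the
proof. \qed

\medskip
\noindent\emph{The proof of Corollary \ref{chern}.}
By \cite[Theorem~1.3]{Yang19}, each of the two curvature conditions is equivalent
to $K_X$ not being pseudo-effective. By \cite[Corollary~0.3]{BDPP13}, this is
equivalent to $X$ being uniruled. Now apply Theorem~\ref{main}. \qed

\section{Uniruled K\"ahler manifolds}\label{seckahler}

Let $X$ be a uniruled compact K\"ahler manifold. Its rational quotient
$X\dashrightarrow B$ is almost holomorphic, with rationally connected general
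fibres of positive dimension \cite{Cam04}. We take $B$ to be a compact K\"ahler
manifold. Choose a projective resolution of indeterminacy
$$X\xleftarrow{\ p\ }X'\xrightarrow{\ f\ }B$$
such that the exceptional locus of $p$ is a simple normal crossing divisor which
does not dominate $B$. Since the general fibre of $f$ is rationally connected, $f$
is projective \cite{CH24} and induces an isomorphism of fundamental groups
\cite{Kol93,BC16}.

\medskip
\noindent\emph{The proof of Theorem \ref{kahler}.}
(1) Write $K_{X'}=p^*K_X+F$, where $F$ is effective and exceptional. Let $E$ be the
reduced sum of the components of $F$ with odd coefficient. Put
$$L=p^*S\otimes\sO_{X'}(\lceil F/2\rceil),\qquad\text{so that}\quad
L^{\otimes2}\cong K_{X'}\otimes\sO_{X'}(E).$$
Since $0\leq\lceil F/2\rceil\leq F$, there are inclusions
$p^*S\to L\to p^*S\otimes\sO_{X'}(F)$. The derived direct images of both outer
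terms are $S$, by Grauert--Riemenschneider vanishing, and the composite induces
the identity. Hence $H^q(X,S)$ is a direct summand of $H^q(X',L)$. It suffices to
prove that $Rf_*L=0$, and this is local on $B$.

The divisor $E$ does not meet a general fibre of $f$. So $K_{X'}+E$ is not
pseudo-effective over $B$. Fix a point of $B$. Choose an $f$-ample divisor $H$
near its fibre, and a small rational $\delta>0$ such that $K_{X'}+E+\delta H$ is
still not relatively pseudo-effective. This divisor is $\Q$-linearly equivalent to
$K_{X'}+\Delta$ for a klt pair $(X',\Delta)$. By \cite{Fuj22}, over a neighbourhood
of the chosen point, its minimal model program with scaling of $H$ ends with a
Mori fibre space. Every step is $(K+E)$-negative. Thus every model is dlt with the
transform of $E$ as boundary, and this transform is $\Q$-Cartier.

By Lemma~\ref{vanish}(2) and (3), the derived direct image to $B$ of the reflexive
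transform of $L$ is the same on all these models. By Lemma~\ref{vanish}(1), it is
zero on the last one. Hence $Rf_*L=0$, and $H^q(X,S)=0$ for all $q$.

Spin structures on $X$ correspond to square roots $S$ of $K_X$. For a K\"ahler
metric, the space of harmonic spinors is $\bigoplus_qH^q(X,S)$ \cite{Hit74}. It is
therefore zero. So $\widehat A(X)$ and the index $\alpha(X)\in KO_{2n}(\mathrm{pt})$
both vanish.

(2) Uniruled K\"ahler curves and surfaces are projective, so we may assume
$n\geq3$. If $X$ is simply connected and spin, then $\alpha(X)=0$ by (1), and
Stolz's theorem \cite{Sto92} applies. If the universal cover is not spin, note
that $u\circ p$ factors through $f$ up to homotopy. Hence
$u_*[X]=u_*p_*[X']=0$, and Theorem~\ref{bordism}(1) applies. \qed

\section{Some open problems}\label{open}

\begin{problem}
Does every uniruled compact K\"ahler manifold admit a Riemannian metric of positive
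scalar curvature?
\end{problem}

By Theorems~\ref{main} and~\ref{kahler}, the remaining manifolds are
non-projective, are not simply connected, and have spin universal cover. Our proof
uses projectivity in two places: to run the minimal model program from $X$ itself,
and to embed its singular models in complex manifolds.

The metrics in Theorem~\ref{main} come from surgery and need not be compatible
with the complex structure. By \cite{Yang20,Ou25}, a compact K\"ahler manifold
carrying a Hermitian metric of positive \emph{Riemannian} scalar curvature is
uniruled.

\begin{problem}
Does every uniruled projective manifold admit a Hermitian metric of positive
Riemannian scalar curvature?
\end{problem}

Theorem~\ref{main} shows that the underlying smooth manifold presents no
obstruction. By \cite{SW26}, such a metric cannot always be K\"ahler.

\section{Examples}

\begin{example}\label{K3}
Let $Y$ be the product of two projective K3 surfaces. It is simply connected and
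spin, with $\widehat A(Y)=4$. So it has no metric of positive scalar curvature. Let
$Y'$ be the blow-up of $Y$ at a point. Then $K_{Y'}$ has degree $-3$ on a line in
the exceptional divisor, so $Y'$ is not spin. By \cite{GL80}, $Y'$ has a metric of
positive scalar curvature. This shows that:
\begin{enumerate}
\item positive scalar curvature is not preserved by blowing down;
\item the converse of Theorem~\ref{main} fails in higher dimensions, since $Y'$ is
not uniruled.
\end{enumerate}
\end{example}

\begin{example}
Let $X$ be a uniruled K\"ahler spin manifold of complex dimension $4k+1\geq5$. Let
$\Sigma$ be a homotopy sphere of dimension $8k+2$ with $\alpha(\Sigma)\neq0$
\cite{Hit74}. By Theorem~\ref{kahler},
$\alpha(X\#\Sigma)=\alpha(\Sigma)\neq0$. Hence $X\#\Sigma$ is homeomorphic to $X$,
but is not diffeomorphic to any uniruled K\"ahler manifold.
\end{example}

\begin{thebibliography}{BCHM10}

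\bibitem[ABS64]{ABS64} M. F. Atiyah, R. Bott and A. Shapiro, Clifford modules,
Topology 3 (1964), suppl.~1, 3--38.

\bibitem[Bal00]{Bal00} P. Balmer, Triangular Witt groups. Part I: The 12-term
localization exact sequence, $K$-Theory 19 (2000), 311--363.

\bibitem[Bal05]{Bal05} P. Balmer, Witt groups, in Handbook of $K$-theory, Springer,
2005, 539--576.

\bibitem[BFM79]{BFM79} P. Baum, W. Fulton and R. MacPherson, Riemann--Roch and
topological $K$-theory for singular varieties, Acta Math. 143 (1979), 155--192.

\bibitem[BCHM10]{BCHM10} C. Birkar, P. Cascini, C. Hacon and J. McKernan, Existence
of minimal models for varieties of log general type, J. Amer. Math. Soc. 23 (2010),
405--468.

\bibitem[BDPP13]{BDPP13} S. Boucksom, J.-P. Demailly, M. P\u aun and T. Peternell,
The pseudo-effective cone of a compact K\"ahler manifold and varieties of negative
Kodaira dimension, J. Algebraic Geom. 22 (2013), 201--248.

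\bibitem[Bro24]{Bro24} G. M. Brown, The sign of scalar curvature on K\"ahler
blowups, arXiv:2405.12189.

\bibitem[BC16]{BC16} Y. Brunebarbe and F. Campana, Fundamental group and
pluridifferentials on compact K\"ahler manifolds, Mosc. Math. J. 16 (2016),
651--658.

\bibitem[Cam04]{Cam04} F. Campana, Orbifolds, special varieties and classification
theory: an appendix, Ann. Inst. Fourier 54 (2004), 631--665.

\bibitem[CRS19]{CRS19} I. Chiose, R. R\u asdeaconu and I. \c Suvaina, Balanced
metrics on uniruled manifolds, Comm. Anal. Geom. 27 (2019), 329--355.

\bibitem[CH24]{CH24} B. Claudon and A. H\"oring, Projectivity criteria for K\"ahler
morphisms, arXiv:2404.13927.

\bibitem[DK70]{DK70} P. Donovan and M. Karoubi, Graded Brauer groups and $K$-theory
with local coefficients, Publ. Math. IH\'ES 38 (1970), 5--25.

\bibitem[EF21]{EF21} J. Ebert and G. Frenck, The Gromov--Lawson--Chernysh surgery
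theorem, Bol. Soc. Mat. Mex. 27 (2021).

\bibitem[F\"uh13]{Fuh13} S. F\"uhring, A smooth variant of Baas--Sullivan theory and
positive scalar curvature, Math. Z. 274 (2013), 1029--1046.

\bibitem[Fuj22]{Fuj22} O. Fujino, Minimal model program for projective morphisms
between complex analytic spaces, arXiv:2201.11315.

\bibitem[GL80]{GL80} M. Gromov and H. B. Lawson, The classification of simply
connected manifolds of positive scalar curvature, Ann. of Math. 111 (1980),
423--434.

\bibitem[HJ20]{HJ20} F. Hebestreit and M. Joachim, Twisted spin cobordism and
positive scalar curvature, J. Topol. 13 (2020), 1--58.

\bibitem[HW12]{HW12} G. Heier and B. Wong, Scalar curvature and uniruledness on
projective manifolds, Comm. Anal. Geom. 20 (2012), 751--764.

\bibitem[Hit74]{Hit74} N. Hitchin, Harmonic spinors, Adv. Math. 14 (1974), 1--55.

\bibitem[Ill71]{Ill71} L. Illusie, Existence de r\'esolutions globales, SGA~6,
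Expos\'e~II, Lecture Notes in Math. 225, Springer, 1971.

\bibitem[Kol93]{Kol93} J. Koll\'ar, Shafarevich maps and plurigenera of algebraic
varieties, Invent. Math. 113 (1993), 177--215.

\bibitem[KM98]{KM98} J. Koll\'ar and S. Mori, Birational geometry of algebraic
varieties, Cambridge University Press, 1998.

\bibitem[MY26]{MY26} Z. Miao and B. Yang, Scalar curvature of blow-ups of compact
K\"ahler manifolds along complex submanifolds, arXiv:2608.22410.

\bibitem[OAI26]{OAI26} OpenAI, Log abundance in characteristic zero, preprint,
September 2026, github.com/openai/math.

\bibitem[Ou25]{Ou25} W. Ou, A characterization of uniruled compact K\"ahler
manifolds, arXiv:2501.18088.

\bibitem[RS01]{RS01} J. Rosenberg and S. Stolz, Metrics of positive scalar curvature
and connections with surgery, in Surveys on surgery theory, Vol.~2, Ann. of Math.
Stud. 149, 2001, 353--386.

\bibitem[SY79]{SY79} R. Schoen and S.-T. Yau, On the structure of manifolds with
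positive scalar curvature, Manuscripta Math. 28 (1979), 159--183.

\bibitem[SW26]{SW26} Z. Sha and J. Wang, Uniruledness and the sign of total scalar
curvature, arXiv:2609.26640.

\bibitem[Sto92]{Sto92} S. Stolz, Simply connected manifolds of positive scalar
curvature, Ann. of Math. 136 (1992), 511--540.

\bibitem[Sto94]{Sto94} S. Stolz, Splitting certain $M\mathrm{Spin}$-module spectra,
Topology 33 (1994), 159--180.

\bibitem[Tak03]{Tak03} S. Takayama, Local simple connectedness of resolutions of
log-terminal singularities, Internat. J. Math. 14 (2003), 825--836.

\bibitem[Tot00]{Tot00} B. Totaro, Chern numbers for singular varieties and elliptic
homology, Ann. of Math. 151 (2000), 757--791.

\bibitem[Wal03]{Wal03} C. Walter, Grothendieck--Witt groups of projective bundles,
preprint, 2003.

\bibitem[Yan19]{Yang19} X. Yang, Scalar curvature on compact complex manifolds,
Trans. Amer. Math. Soc. 371 (2019), 2073--2087.

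\bibitem[Yan20]{Yang20} X. Yang, Scalar curvature, Kodaira dimension and
$\widehat A$-genus, Math. Z. 295 (2020), 365--380.

\bibitem[Yau74]{Yau74} S.-T. Yau, On the curvature of compact Hermitian manifolds,
Invent. Math. 25 (1974), 213--239.

\bibitem[Zib11]{Zib11} M. Zibrowius, Witt groups of complex cellular varieties,
Doc. Math. 16 (2011), 465--511.

\end{thebibliography}
\end{document}
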